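\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,esint}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\title{Ricci Flow of Reifenberg RCD Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
We show that, in every dimension, a compact noncollapsed $\RCD(K,n)$ space which is $(\eps,R)$-Reifenberg flat with $\eps$ small is the initial value of a canonical smooth Ricci flow, and that this flow has scalar curvature at least $nK$. The space is not assumed to be a limit of manifolds with a curvature bound, nor to have almost isometric charts. It follows that the obstructions to positive scalar curvature apply to these spaces. For instance, such an $\RCD(0,4)$ space which is homeomorphic to a K3 surface is a smooth Ricci flat manifold.
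\end{abstract}

\tableofcontents

\section{Introduction}
A family of Riemannian metrics $(g(t))_{t\in(0,T]}$ on a closed manifold $M^n$ is a Ricci flow if
\begin{equation}
\partial_t g=-2\Ric(g).
\end{equation}
By a theorem of Hamilton \cite{Ham}, every smooth metric has exactly one such evolution for a short time. More generally, a compact metric space $(X,d)$ is called the initial value of the flow if $X$ can be identified with $M$ in such a way that $d_{g(t)}\to d$ uniformly as $t\to0$.

\vspace{3mm}

A basic problem is to decide whether a metric space with a synthetic lower curvature bound, such as an Alexandrov or an $\RCD$ space, is the initial value of a Ricci flow, and what remains of the bound along the flow (see the survey \cite{Sim3}). Apart from surfaces \cite{Ric,FR} and the K\"ahler setting, the known existence theorems are mainly of two kinds. The first kind starts from a metric tensor which is a small perturbation of a smooth one \cite{Sim1,KoL}. The second starts from a limit of smooth manifolds which satisfy a curvature bound \cite{Sim2,ST,BCW}. In particular, Perelman's pseudolocality theorem gives a flow from almost Euclidean \emph{Ricci limit spaces} \cite{Per,CM}. Uniqueness, for flows whose existence is assumed, has been studied in \cite{DSS,Flo,FLS}. An $\RCD$ space, however, does not come with an approximating sequence. The bi-Lipschitz charts recently announced in \cite{OAI} have a dimensional constant, whereas the perturbative theory needs a constant close to $1$.

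\vspace{3mm}

In this paper we solve the existence problem, in all dimensions, for the following class.

\begin{definition}[Reifenberg flat $\RCD$ spaces \cite{CC,DG}]
A compact metric space $(X,d)$ is a \textbf{noncollapsed $\RCD(K,n)$ space} if $(X,d,\m)$ satisfies the $\RCD(K,n)$ condition for $\m=\mathcal H^n$. We call it $(\eps,R)$-\textbf{Reifenberg flat} if $|K|R^2\le1$ and
\begin{equation}
d_{GH}\big(B(x,r),B^n(0,r)\big)\le\eps r\qquad\text{for all }x\in X,\ 0<r\le R.
\end{equation}
\end{definition}

By volume comparison and volume rigidity \cite{DG}, this holds for some $R$ as soon as the volume density is everywhere close enough to $1$. The class therefore contains the compact Alexandrov spaces with almost Euclidean tangent cones \cite{Pet,ZZ} and the noncollapsed $\RCD(n-1,n)$ spaces of almost maximal volume. Singular points may be dense, and even when there are none the distance need not come from a H\"older continuous metric tensor \cite{CN}.

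\begin{theorem}\label{first}
For every $n\ge2$ and $\delta>0$ there are $\eps,c>0$ with the following property. Every $(\eps,R)$-Reifenberg flat noncollapsed $\RCD(K,n)$ space $X$ carries a smooth structure and a Ricci flow $(g(t))_{t\in(0,cR^2]}$ such that
\begin{equation}
|\Rm|\le\frac{\delta}{t},\qquad \mathrm{inj}\ge\sqrt t,\qquad \Scal\ge nK,
\end{equation}
and, as $t\to0$, $d_{g(t)}\to d$ uniformly and $\vol_{g(t)}\to\mathcal H^n$ weakly.
\end{theorem}

The constant $nK$ is optimal, as Einstein manifolds show. We do not obtain a lower bound for $\Ric(g(t))$, a kind of bound which the flow fails to preserve already in dimension four \cite{Max}, and we do not show that $X$ is a Ricci limit space. The scalar bound is enough to bring index theory to bear on $X$.

\begin{corollary}\label{psc}
Let $X$ be as in Theorem \ref{first}, with $K\ge0$. Then either $X$ is homeomorphic to a manifold of positive scalar curvature, or $K=0$ and $X$ is isometric to a smooth Ricci flat manifold. The second alternative holds whenever $X$ is spin and $\hat A(X)\neq0$, for example when $X$ is homeomorphic to a K3 surface.
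\end{corollary}

To our knowledge, for $n\ge4$ the existence of a flow and Corollary \ref{psc} are both new, even when all tangent cones are Euclidean.

\vspace{3mm}

To say in which sense the flow is canonical, we need a way to compare it with $X$ at scale $\sqrt t$. For a harmonic map $u:B(x,r)\to\R^n$ on a ball of $X$, define its Gram matrix and its \emph{defect} by
\begin{equation}
G_u=\big(\langle\nabla u^i,\nabla u^j\rangle\big)_{i,j},\qquad [u]_{x,r}^2=r^{-n}\int_{B(x,r)}|G_u-I|^2\,d\m .
\end{equation}

\begin{definition}[Approximations, physical flows]\label{def_app}
Let $(g(t))_{t\in(0,T]}$ be a smooth family of metrics on a closed connected manifold $M^n$. Let $F_t:X\to M$ be Lipschitz maps, $C^1$ in $t$, such that $F_t(X)$ is $\sqrt t$-dense in $(M,g(t))$. We say that $(g,F)$ \textbf{follows $X$ with error} $\omega$, a Borel function on $X\times(0,T]$, if the following holds for every $(x,t)$, with $r=\sqrt t$. There are a harmonic map $u:B(x,40r)\to\R^n$ with $u(x)=0$, and coordinates $y:U\to B^n(0,10r)$ on $M$ with $B(x,9r)\subseteq F_t^{-1}(U)\subseteq B(x,11r)$, such that $\omega(x,t)$ bounds each of
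\begin{enumerate}
\item $[u]_{x,40r}$;
\item $r^j|\partial^j(g_{ik}(t)-\delta_{ik})|$ for $0\le j\le10$, and $t|\partial_tg|$, on $U$;
\item $r^{-1}|y\circ F_t-u|$, $\ |\nabla(y\circ F_t-u)|$ and $r|\partial_tF_t|$, on $F_t^{-1}(U)$.
\end{enumerate}
We call $(g,F)$ a $\delta$-\textbf{approximation} of $X$ if moreover $\omega\le\delta$ and
\begin{equation}\label{morrey}
\int_{B(x,\rho)}\omega(\cdot,t)^2\,d\m\le\delta^2\rho^n\Big(\frac t{\rho^2}\Big)^{9/10}\qquad\text{whenever }t\le\rho^2\le T.
\end{equation}
A $\delta$-approximation which is a Ricci flow is a $\delta$-\textbf{physical flow}.
\end{definition}

For small $\delta$ the maps $F_t$ converge to a homeomorphism (Lemma \ref{ident}), which we use to identify $M$ with $X$. If $X$ is smooth, then Hamilton's flow with $F_t=\mathrm{id}$ has error $O(t)$, so it is physical for a short time.

\begin{theorem}[Main theorem]\label{main}
There is $\delta_0(n)>0$ such that for every $\delta\in(0,\delta_0]$ there are $\eps,c>0$ with the following property. Every $(\eps,R)$-Reifenberg flat noncollapsed $\RCD(K,n)$ space $X$ has a $\delta$-physical flow on $(0,cR^2]$, and this flow has the properties listed in Theorem \ref{first}. Any two $\delta_0$-physical flows of $X$ coincide while both exist. In particular, every isometry of $X$ is a smooth isometry of every $g(t)$.
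\end{theorem}

\vspace{3mm}

We now describe the proof. Its plan is the one by which Hershkovits \cite{Her} ran the mean curvature flow from Reifenberg subsets of Euclidean space, and the term ``physical'' is also his. One smooths the initial object at a small scale and flows. At each later time $t$, one compares the flow with the fresh approximation which flatness provides at scale $\sqrt t$. In \cite{Her} the error made at scale $r$ is a displacement of size $\eps r$, which is negligible at larger scales. An error in a metric tensor has no dimension, so it does not fade in this way. Indeed, flatness alone cannot suffice here: a flat torus with its distance raised to a power slightly below $1$ is Reifenberg flat, but is not a length space. What the $\RCD$ condition adds is that the errors decay \emph{in the mean}, as in \eqref{morrey}.

\begin{theorem}[Approximation]\label{approx}
Given $\delta>0$, if $\eps$ is small enough then $X$ has a $\delta$-approximation $(\bar g,\bar F)$ on $(0,T]$, where $T=10^{-20}\eps R^2$.
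\end{theorem}

This refines the smooth approximations of \cite{CC,FIKLN}, whose errors are measured uniformly. The decay comes from the transformation theorem of \cite{CJN,BNS}. Since the flow averages over distances of order $\sqrt t$, decay in the mean is all that the iteration needs.

\begin{theorem}[Uniform estimates]\label{uniform}
Let $\delta$ be small. For every $s\in(0,T)$, the Ricci flow which starts from $\bar g(s)$ at time $s$ exists up to time $T$. In the DeTurck gauge it has the form $\bar g+h$, where for $s\le t\le\rho^2\le T$
\begin{equation}\label{unif}
|h|\le C\delta,\qquad\int_{B(x,\rho)}|h(t)|^2\,d\vol_{\bar g(t)}\le C\delta^2\rho^n\Big(\frac t{\rho^2}\Big)^{9/10}.
\end{equation}
\end{theorem}

Letting $s\to0$ gives a physical flow. Uniqueness also follows the pattern of \cite{Her}. A potential of size $\delta/t$ amplifies a difference only by a small power of $t/s$, and the initial closeness beats this power.

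\begin{theorem}[Separation estimate]\label{separation}
Let $g_1,g_2$ be $\delta_0$-physical flows of $X$ on $(0,T']$, where $T'\le T$. For $0<s\le t\le T'$ there is a diffeomorphism $\Phi_{s,t}$ between the underlying manifolds such that
\begin{equation}
|\Phi_{s,t}^*g_2(t)-g_1(t)|\le C(s/t)^{1/3},\qquad d_{g_2(t)}(\Phi_{s,t}(x),x)\le Cs^{1/3}t^{1/6}.
\end{equation}
\end{theorem}

The most delicate point is the curvature bound, since the metrics $\bar g(s)$ only satisfy $\Scal\ge-C\delta/s$.

\begin{theorem}[Scalar curvature]\label{scalar}
If $\delta$ is small, the flow obtained from Theorem \ref{uniform} satisfies $\Scal\ge nK$.
\end{theorem}

As in \cite{Bam,BG,JSZ}, where the initial datum is a continuous metric tensor, we carry the scalar curvature back toward $t=0$ by a heat equation. At time $t$, the function $\Scal-nK$ agrees weakly with the nonnegative measure in Bochner's inequality on $X$, up to a divergence and a quadratic error $\omega^2/t$. Near singularities of codimension two this error has the same scaling as the main term. An improvement of flatness lemma shows that the Bochner measure absorbs it after summation over all scales.

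\vspace{3mm}

Section \ref{prelim} collects the facts we use about $X$ and proves Theorem \ref{approx}. Section \ref{exist} proves Theorem \ref{uniform} and constructs the flow. Section \ref{uniq} proves Theorem \ref{separation} and deduces the main results, assuming Theorem \ref{scalar}. That theorem is proved in Section \ref{scal_sec}.

\section{Preliminaries}\label{prelim}
We rescale so that $R=\eps^{-1/2}$. Then $|K|\le\eps$ and $T=10^{-20}$. All scales $r$ are at most $1$, the constants $C,c$ depend only on $n$, and $\eps$ is as small as the context requires. If $\eps_k\to0$ and $r_k\le1$, the rescaled spaces $(X_k,d/r_k,x_k)$ converge to $\R^n$, together with their Hausdorff measures \cite{DG}. Arguments ``by compactness'' refer to such sequences.

We use the following known results.
\begin{enumerate}[label=(\Alph*)]
\item $\m(B(x,r))$ is comparable to $r^n$, and the Bishop--Gromov and Poincar\'e inequalities hold \cite{DG,Raj}. For Lipschitz $f$, $|\nabla f|$ is a.e.\ the pointwise Lipschitz constant \cite{Che}, and a Sobolev function with $|\nabla f|\le1$ is locally $1$-Lipschitz \cite{AGS}. There are cutoff functions $\zeta$ for $B(x,r/2)\subset B(x,r)$ with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$ \cite{MN}. Harmonic functions satisfy the gradient estimate $\sup_{B(x,r/2)}|\nabla f|^2\le Cr^{-2}\fint_{B(x,r)}f^2$ \cite{Jia}.

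\item (Bochner's inequality \cite{Sav,Gig}.) If $f,f'$ are harmonic, then $\langle\nabla f,\nabla f'\rangle\in W^{1,2}_{loc}$, with gradient at most $|\Hess f||\nabla f'|+|\Hess f'||\nabla f|$, and as measures
\[
\mu_f:=\tfrac12\Delta|\nabla f|^2-K|\nabla f|^2\m\ \ge\ |\Hess f|^2\m .
\]
The first statement also holds when $f$ is Lipschitz with $\Delta f\in W^{1,2}(X)$, in which case $\Hess f\in L^2$. For a harmonic map $u$ we put $\mu_u=\sum_i\mu_{u^i}$. Polarization gives $|\frac12\Delta G_u^{ij}-KG_u^{ij}\m|\le\mu_u$.

\item $X$ is a topological manifold \cite{CC}. For every $\eta>0$ it is covered, up to a null set, by countably many Borel sets which are $(1+\eta)$-bi-Lipschitz to subsets of $\R^n$ \cite{MN,DG}. Hence the tangent spaces have dimension $n$ a.e. Applying the Euclidean area formula on these sets and letting $\eta\to0$, we get $\int_E\chi(u)\sqrt{\det G_u}\,d\m=\int_{u(E)}\chi\,dy$ for injective Lipschitz maps $u:E\to\R^n$.

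\item (\cite{AH1,AH2}.) Along a sequence converging to $\R^n$, functions bounded in $W^{1,2}$ on a ball subconverge strongly in $L^2_{loc}$. Harmonic functions bounded in $L^2$ subconverge locally uniformly to a harmonic function, and the inner products of the gradients of two such sequences converge strongly in $L^2_{loc}$. On any fixed ball, every harmonic function on $\R^n$ arises as such a limit.

\item (Transformation theorem \cite{CJN,BNS,HP}.) Given $\eta>0$, suppose that $\eps$ and $[u]_{x,r}$ are small enough. Then for $z\in B(x,r/2)$ and $s\le r/4$ there is a matrix $\Theta$ with
\[
\fint_{B(z,s)}G_{\Theta u}=I,\quad [\Theta u]_{z,s}\le\eta,\quad \sup_{B(z,s)}|\nabla\Theta u|\le C,\quad|\Theta|\le C(r/s)^{\eta}.
\]
\end{enumerate}

\begin{lemma}\label{chart}
Let $u$ be harmonic on $B(x,r)$, with $u(x)=0$ and $[u]_{x,r}$ small. On $B(x,r/2)$ the map $u$ is injective, $|\nabla u|\le C$, and $\big||u(z)-u(z')|-d(z,z')\big|\le10^{-10}r$. Moreover
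\begin{equation}\label{hess}
\mu_u(B(x,r/2))\le Cr^{n-2}([u]_{x,r}+\eps r^2),
\end{equation}
and for bounded Borel functions $\chi$ supported in $B^n(0,r/4)$
\begin{equation}\label{area}
\int_{B(x,r/2)}\chi(u)\sqrt{\det G_u}\,d\m=\int_{\R^n}\chi\,dy.
\end{equation}
\end{lemma}
\begin{proof}
The gradient bound is in (A). The distance estimate follows by compactness from (D), because a harmonic map of a Euclidean ball with $G=I$ is an isometry. It shows that $u$ separates distant points. Applied to $\Theta u$ on $B(z,4d(z,z'))$, it shows that $u$ separates nearby points. The image of $B(x,r/2)$ is open by invariance of domain, and is relatively closed in $B^n(0,r/4)$ by the distance estimate. So it contains that ball, and (C) gives \eqref{area}. For \eqref{hess}, integrate a cutoff function against $\mu_u=\frac12\Delta(\tr G_u-n)-K\tr G_u\,\m$.
\end{proof}

\begin{lemma}[Rigidity]\label{rigid}
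If $u,\tilde u$ are harmonic on $B(x,r)$ with defects at most $\omega$, there is a rigid motion $A$ such that
\begin{equation}
r^{-1}|\tilde u-Au|+|\nabla(\tilde u-Au)|\le C\omega\qquad\text{on }B(x,r/2).
\end{equation}
\end{lemma}
\begin{proof}
Put $\lambda(z,s)=\min_{A\in O(n)}\|\nabla(\tilde u-Au)\|_{L^\infty(B(z,s))}$. It suffices to show $\lambda(x,r/2)\le C\omega$. By (A), $\lambda(x,r/2)\le C(1+\omega)$. We claim that for each $\eta>0$, if $\eps$ is small,
\begin{equation}\label{rig1}
\lambda(x,r/4)\le\eta\lambda(x,r/2)+C_\eta\omega .
\end{equation}
Otherwise there are counterexamples with $r=1$, $\eps_k\to0$ and $C_\eta=k$. Writing $\lambda_k=\lambda(x_k,1/2)$, we have $\omega_k\to0$ and $\omega_k/\lambda_k\to0$. We may assume that both maps vanish at $x_k$, and that $A=I$ realizes $\lambda_k$. Both maps converge to isometries, so $\lambda_k\to0$ by the gradient estimate, and we may assume $u_k\to\mathrm{id}$. The harmonic maps $(\tilde u_k-u_k)/\lambda_k$ subconverge on $B^n(0,1/2)$ to some $w$. Dividing $G_{\tilde u_k}-G_{u_k}$ by $\lambda_k$, we get $\partial_iw^j+\partial_jw^i=0$, so $w(y)=Sy$ with $S$ antisymmetric. Then $(\tilde u_k-e^{\lambda_kS}u_k)/\lambda_k\to0$ locally uniformly. The gradient estimate gives $\lambda(x_k,1/4)/\lambda_k\to0$, a contradiction.

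Call $(z,s)$ admissible if $d(x,z)+2s\le r$. On $B(z,2s)$ the defects are then at most $\omega'=(r/s)^{n/2}\omega$, and
\begin{equation}\label{rig2}
\lambda(z,s)\le C\sup_{z'\in B(z,s)}\lambda(z',s/8)+C\omega'.
\end{equation}
This is trivial unless $\omega'$ is small. In that case $|G_u-I|\le\frac12$ on a subset of positive measure of every $B(z',s/16)$. So the optimal matrices at centers at most $s/16$ apart differ by at most $C\sup\lambda(z',s/8)$, and \eqref{rig2} follows by chaining along geodesics from $z$. The supremum $Q$ of $s^{n/2}\lambda(z,s)$ over admissible pairs is finite. By \eqref{rig2}, and \eqref{rig1} on the balls $B(z',s/2)$, it satisfies $Q\le C\eta Q+C_\eta r^{n/2}\omega$. Fixing $\eta$ small finishes the proof.
\end{proof}

Define the \emph{excess} of $X$ by
\begin{equation}
e(x,r)=\eps r^2+\inf_u\,[u]_{x,r},\qquad \bar e(x,t)=e(x,10^8\sqrt t).
\end{equation}
It is lower semicontinuous, by the gradient estimate and Fatou's lemma. By restriction, $e(z,s)\le(r/s)^{n/2}e(x,r)$ whenever $d(x,z)+s\le r$.

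\begin{lemma}[Decay in the mean]\label{mean}
Given $\delta>0$, if $\eps$ is small then $e\le\delta$, and for $r\le\rho\le1/8$
\begin{equation}
\int_{B(x,\rho)}e(\cdot,r)^2\,d\m\le\delta^2\rho^n(r/\rho)^{9/5}.
\end{equation}
\end{lemma}
\begin{proof}
By compactness and (D), applied to the coordinate functions, $\sup e\to0$ as $\eps\to0$. Choose $u$ with $[u]_{x,8\rho}\le e(x,8\rho)$. For $z\in B(x,\rho)$, take $\Theta$ on $B(z,r)$ from (E), with $\eta=1/10$. The Poincar\'e inequality for $G_{\Theta u}$ gives
\[
e(z,r)^2\le C(\rho/r)^{1/5}r^{2-n}\int_{B(z,r)}|\Hess u|^2\,d\m+2\eps^2r^4.
\]
Integrate in $z$ and use \eqref{hess}.
\end{proof}

We prove Theorem \ref{approx} in a more precise form. Put $Q(x,t)=B(x,20\sqrt t)\times[t/2,t]$. We show that $(\bar g,\bar F)$ can be chosen to follow $X$ with error $C\bar e$, and so that for all $j\ge0$
\begin{equation}\label{back}
t^{1+j/2}\big(|\bar\nabla^j\partial_t\bar g|+|\bar\nabla^j\Rm(\bar g)|\big)\le C_j\,\bar e(x,t)\qquad\text{on }Q(x,t).
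\end{equation}
Here $M$ is identified with $X$ by Lemma \ref{ident} below. The theorem then follows from Lemma \ref{mean}. The gluing device in Step 3 is standard, see e.g.\ \cite{KL}.

\begin{proof}[Proof of Theorem \ref{approx}]
\emph{Step 1. Charts.} For each scale $2^{-k}\le10^{-8}$ choose a maximal $2^{-k}$-separated subset of $X$. List all these points, with their scales, as $(x_a,r_a)$. Let $u_a$ be harmonic on $B(x_a,10^5r_a)$, with $u_a(x_a)=0$ and defect at most $e(x_a,10^5r_a)$, and put $e_a=e(x_a,10^7r_a)$. Below, $O(e_a)$ is measured after a parabolic rescaling which makes $r_a=1$. For smooth maps it includes all derivatives in space and time. For maps on $X$ it includes the gradient and the first time derivative.

Call $b$ a neighbor of $a$ if $\frac1{32}\le r_b/r_a\le32$ and $d(x_a,x_b)\le400r_a$. There are at most $C$ neighbors, and their defects are at most $Ce_a$. Lemma \ref{rigid} gives rigid motions $A_{ba}$ with
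\begin{equation}\label{trans}
u_b=A_{ba}u_a+O(e_a)\qquad\text{on }B(x_a,1000r_a),
\end{equation}
the error being controlled by the defects of $u_a$ and $u_b$. If $b'$ is a neighbor of both $a$ and $b$, comparing three such relations on $B(x_b,r_b)$ gives $A_{b'b}A_{ba}=A_{b'a}+O(e_a)$.

\emph{Step 2. Sheets.} Fix a smooth $\zeta:\R^n\times(0,\infty)\to[0,1]$, equal to $1$ on $\{|y|\le2,\ \frac12\le\sqrt t\le2\}$ and supported in $\{|y|<3,\ \frac14<\sqrt t<4\}$. Put $\sigma_a(y,t)=\zeta(y/r_a,t/r_a^2)\,(y,r_a)$. For $t<2T$ we define maps into the Hilbert sum $\bigoplus_b(\R^n\times\R)$, whose points we write as $p=(p_b',p_b'')_b$:
\[
\Psi_t(x)=\big(\sigma_b(u_b(x),t)\big)_b,\qquad S_a(y,t)=\big(\sigma_b(A_{ba}y,t)\big)_{b\text{ a neighbor of }a}.
\]
The $b$-th entry of $\Psi_t$ is extended by zero outside $B(x_b,4r_b)$. The map $S_a$ is defined for $|y|<100r_a$ and $r_a/8<\sqrt t<8r_a$, and its remaining entries are zero. Only neighbors of $a$ contribute to $\Psi_t$ in this range. So Step 1 gives, wherever both sides are defined,
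\begin{equation}\label{sheets}
\Psi_t=S_a(u_a,t)+O(e_a),\qquad S_a(y,t)=S_b(A_{ba}y,t)+O(e_a).
\end{equation}
For each $(y,t)$ there is a neighbor $b$ with $\sqrt t/2\le r_b\le\sqrt t$ and $|A_{ba}y|\le1.1r_b$. Near $S_a(y,t)$, the map $p\mapsto A_{ba}^{-1}(r_bp_b'/p_b'')$ is a left inverse of $S_a(\cdot,t)$ with bounded derivatives. Thus $S_a(\cdot,t)$ is an embedding with uniform bounds, and away from its boundary it has a tubular neighborhood of radius comparable to $r_a$. Let $\pi_a(p,t)$ be the nearest point projection to this sheet. Let $\Pi_a(p,t)$ be the orthogonal projection to its normal space at $\pi_a(p,t)$.

\emph{Step 3. The manifold.} Let $\mathcal N=\{(p,t):\mathrm{dist}(p,\Psi_t(X))<c\sqrt t\}$, with $c$ small. Fix a smooth $\vartheta\ge0$ which vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. Normalize the functions $\zeta(0,t/r_a^2)\vartheta(p_a''/r_a)$ to a partition of unity $\{\alpha_a\}$ on $\mathcal N$. If $|p-\Psi_t(x)|<c\sqrt t$ and $\alpha_a(p,t)\neq0$, then $d(x,x_a)<4r_a$, so $\pi_a(p,t)$ is defined. Put $\pi=\sum\alpha_a\pi_a$, and let $\Pi$ be the spectral projection of $\sum\alpha_a\Pi_a$ for the part of its spectrum near $1$. Define
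\[
\mathcal M=\{(p,t)\in\mathcal N:\ \Pi(p,t)(p-\pi(p,t))=0\},
\]
and denote its time slices by $M_t$.

Let $r_a/4<\sqrt t<4r_a$. Near $\Psi_t(B(x_a,50r_a))$, \eqref{sheets} gives $\pi=\pi_a+O(e_a)$ and $\Pi=\Pi_a+O(e_a)$. As $\Pi_a$ is injective on the range of $\Pi$, the equation of $\mathcal M$ is equivalent there to $\Pi_a\Pi(p-\pi)=0$. The left side is normal to the sheet and equals $p-\pi_a(p,t)+O(e_a)$. By the implicit function theorem, over $\{|y|<40r_a\}$ the set $\mathcal M$ is a normal graph of size $O(e_a)$. Hence $\mathcal M$ is a manifold on which $t$ is a proper submersion. The maps $y_a=S_a^{-1}\circ\pi_a$ are coordinates on $M_t$, and $y_b=A_{ba}y_a+O(e_a)$.

\emph{Step 4. Metrics and maps.} Let $Z_a$ be the vector field on $\mathcal M$ with $Z_at=1$ and $Z_ay_a=0$. Put $Z=\sum\alpha_aZ_a$, and let $\bar g=\sum\alpha_a|dy_a|^2$ on each slice. Let $\bar F_t$ be $\Psi_t$ followed by the nearest point projection to $M_t$. Then
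\[
Z=Z_a+O(e_a),\qquad\bar g=|dy_a|^2+O(e_a),\qquad y_a\circ\bar F_t=u_a+O(e_a).
\]
The flow of $Z$ identifies all slices with one closed manifold $M$, which is connected because $X$ is. Under this identification $\partial_t\bar g=O(e_a)$ and $|\partial_t\bar F_t|\le Ce_a/r_a$. The set $\bar F_t(X)$ is $\sqrt t$-dense by construction.

Given $(x,t)$ and $r=\sqrt t$, choose $a$ with $r/2\le r_a\le r$ and $d(x,x_a)\le r_a$. Take $u=u_a-u_a(x)$ and $y=y_a-u_a(x)$. If $\bar F_t(x')\in U$, then the entry of $\Psi_t(x')$ used for the left inverse in Step 2 is nonzero. This forces $x'\in B(x_a,40r_a)$, and then $d(x,x')<11r$ by Lemma \ref{chart}. The other requirements of Definition \ref{def_app} hold with error $Ce_a$. Finally, $e_a\le C\bar e(x,t)$ for the index $a$ chosen at any point of $Q(x,t)$, which gives \eqref{back}.
\end{proof}

We end with two facts about an arbitrary $\delta$-approximation $(g,F)$ with $\delta$ small. We write $d_t$ and $\vol_t$ for the distance and the volume of $g(t)$, and $r=\sqrt t$. The letters $u,y$ always denote the maps of Definition \ref{def_app} at $(x,t)$.

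\begin{lemma}\label{ident}
The maps $F_t$ converge uniformly to a homeomorphism $F_0$. Identifying $X$ with $M$ by $F_0$, we have
\begin{equation}
d_t(x,F_t(x))\le C\delta r,\qquad|d_t-d|\le\tfrac1{10}(d+r),\qquad|\Rm|\le C\delta/t,\qquad\mathrm{inj}\ge r.
\end{equation}
\end{lemma}
\begin{proof}
The sets $\{|y|<2r\}$ cover $M$. This gives the last two bounds, and also $|\partial_tg|\le\delta/t$, so that
\begin{equation}\label{distort}
(s/t)^{\delta}g(s)\le g(t)\le(t/s)^{\delta}g(s)\qquad(s\le t).
\end{equation}
Thus $|\partial_sF_s|_{g(t)}\le(t/s)^\delta\delta/\sqrt s$, which is integrable in $s$. This gives the convergence and the first bound. By Definition \ref{def_app} and Lemma \ref{chart}, $d_t(F_0x,F_0x')$ and $d(x,x')$ differ by at most $r/100$ whenever one of them is at most $2r$. So $F_0$ is injective. It is onto, since its image is $2\sqrt t$-dense for $g(t)$ for every $t$, and \eqref{distort} holds. The second bound follows by cutting geodesics of either distance into pieces of length $r$.
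\end{proof}

In particular $B(x,r)$ has size comparable to $r^n$ for both $\m$ and $\vol_t$. We will pass between integrals on $X$ and on $M$ by applying Fubini's theorem to local estimates on such balls.

Fix a smooth $k\ge0$ which equals $1$ on $[0,4]$ and is supported in $[0,9)$. Define a partition of unity on $M$, indexed by $z\in X$, by
\begin{equation}
\psi_z(p)=\frac{k\big(d_t(p,F_tz)^2/t\big)}{\int_Xk\big(d_t(p,F_tz')^2/t\big)\,d\m(z')}.
\end{equation}
Let $k_r(y)$ be the multiple of $k(|y|^2/t)$ which has integral $1$ on $\R^n$.

\begin{lemma}[Averaging]\label{average}
We have $r^{n+j}|\nabla^j\psi_z|\le C$ for $j\le3$. Write $\omega=\omega(x,t)$, and let $|y(p)|\le4r$. Then $\psi_z(p)=0$ unless $z\in B(x,8r)$, and for such $z$
\[
\psi_z(p)=k_r(y(p)-u(z))+O(r^{-n}\omega).
\]
Moreover
\[
\int_X\psi_z(p)\,u(z)\,d\m(z)=y(p)+O(r\omega),\qquad\int_M\psi_x\,d\vol_t=1+O(\omega).
\]
The first two expansions may be differentiated once in $p$, at the cost of a factor $r^{-1}$.
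\end{lemma}
\begin{proof}
In the coordinates $y$, the function $d_t^2$ is within $O(\omega)$ of the Euclidean one in the scale invariant $C^3$ norm, and $y\circ F_t=u+O(r\omega)$. So the numerator of $\psi_z(p)$ is $k(|y(p)-u(z)|^2/t)+O(\omega)$. By \eqref{area},
\begin{equation}\label{area2}
\int\chi(u)\,d\m=\int\chi\,dy+O(r^n\omega\sup|\chi|)
\end{equation}
for $\chi$ supported in $B^n(0,10r)$. This evaluates the denominator and the integrals, because $k_r$ is radial.
\end{proof}

\section{Uniform Estimates and Existence of the Flow}\label{exist}
Section \ref{deturck_sec} contains an energy estimate for the Ricci--DeTurck flow, in the spirit of \cite{SSS,DSS}. We use it to pass from scale to scale in Section \ref{iter_sec}. In Section \ref{init_sec} we show that the resulting flow has initial value $X$.

\subsection{An Estimate for the Ricci--DeTurck Flow}\label{deturck_sec}
In this subsection $(\bar g,\bar F)$ is any $\delta$-approximation, and norms, derivatives and volumes refer to $\bar g(t)$. The Ricci--DeTurck flow with this background is
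\begin{equation}\label{rdt}
\partial_tg=-2\Ric(g)+\mathcal L_Wg,\qquad W^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma_{ij}^k).
\end{equation}
If $\chi_t$ is the flow of $-W$, then $\chi_t^*g(t)$ is a Ricci flow. The difference $h=g-\bar g$ satisfies (see \cite{Sim1})
\begin{equation}\label{heq}
\partial_th=g^{ij}\nabla_i\nabla_jh+\nabla h*\nabla h+\Rm(\bar g)*h-t^{-1}S,\qquad S=t\big(\partial_t\bar g+2\Ric(\bar g)\big),
\end{equation}
where the contractions have coefficients depending smoothly on $h$.

We recall the regularity theory for such diagonal systems (\cite{Sim1}, \cite[Ch.~VII]{LSU}). There is $\delta_1(n)>0$ such that a solution with $|h|\le\delta_1$ satisfies scale invariant interior estimates for its derivatives, and can be continued as long as this bound holds. Given these estimates, \eqref{heq} is a linear system with bounded coefficients. So the derivatives of $h$ in a parabolic cylinder are bounded linearly by the $L^2$ mean of $h$, and by $S$ and its derivatives, in a larger cylinder.

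Fix a small $c_0(n)>0$. Call a positive Lipschitz function $\phi$ on space-time \emph{slow} if $t|\nabla\log\phi|^2+t|\partial_t\log\phi|\le c_0$, and write $\|h(t)\|_\phi^2=\int_M|h|^2\phi\,d\vol_t$.

\begin{lemma}\label{energy}
Let $\delta$ and $\delta_1$ be small, and let $g$ solve \eqref{rdt} on $[s,t]$ with $|h|\le\delta_1$. For every slow $\phi$,
\begin{equation}\label{en1}
\|h(t)\|_\phi\le\Big(\frac ts\Big)^{1/10}\|h(s)\|_\phi+C\int_s^t\Big(\frac t\tau\Big)^{1/10}\|S(\tau)\|_\phi\frac{d\tau}\tau .
\end{equation}
If $t\ge2s$, or if $h(s)=0$ and $h$ is extended by zero to earlier times, then
\begin{equation}\label{en2}
|h|^2(x,t)\le C\fint_{Q(x,t)}|h|^2+C\sup_{Q(x,t)}|S|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The terms of size $|h||\nabla h|^2$ can be absorbed, so \eqref{heq} gives
\begin{equation}\label{sub}
\partial_t|h|^2\le\nabla_i(g^{ij}\nabla_j|h|^2)-|\nabla h|^2+Ct^{-1}\big(\delta|h|^2+|S||h|\big).
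\end{equation}
The local maximum principle for subsolutions \cite[Ch.~III]{LSU} yields \eqref{en2}. Next, multiply by $\phi$, integrate by parts, and use $C|h||\nabla h||\nabla\phi|\le|\nabla h|^2\phi+Cc_0t^{-1}|h|^2\phi$. We get
\[
t\frac d{dt}\|h\|_\phi^2\le C(\delta+c_0)\|h\|_\phi^2+C\|S\|_\phi\|h\|_\phi ,
\]
which gives \eqref{en1} once $C(\delta+c_0)\le1/5$.
\end{proof}

By \eqref{distort}, the weight $\phi_{x,\rho}=\exp\big(-\sqrt{c_0}\,d_{\rho^2}(x,\cdot)/\rho\big)$ is slow for $t\le\rho^2$. Suppose that a tensor $J$ at a time $t\le\rho^2$ satisfies $|J|\le C\omega(z,t)$ on $B(z,\sqrt t)$ for every $z$, where $\omega$ satisfies \eqref{morrey}. Then
\begin{equation}\label{weight}
\|J\|_{\phi_{x,\rho}}\le C\delta\rho^{n/2}(t/\rho^2)^{9/20}.
\end{equation}
Indeed, Fubini's theorem bounds the square of the left side by $C\int_X\omega^2\phi_{x,\rho}\,d\m$. We then sum \eqref{morrey} over a $\rho$-net. The sum converges, because by Bishop--Gromov the net has at most $Cj^ne^{C\sqrt\eps j}$ points in $B(x,j\rho)$.

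\subsection{Passing from Scale to Scale}\label{iter_sec}
From now on $(\bar g,\bar F)$ is the approximation constructed in Section \ref{prelim}.

\begin{proof}[Proof of Theorem \ref{uniform}]
Solve \eqref{rdt} with $h(s)=0$, and consider the maximal time interval on which $|h|\le\delta_1$. On it, \eqref{en1} and \eqref{weight} give, for $t\le\rho^2$,
\[
\|h(t)\|_{\phi_{x,\rho}}\le C\delta\rho^{n/2}\int_s^t\Big(\frac t\tau\Big)^{1/10}\Big(\frac\tau{\rho^2}\Big)^{9/20}\frac{d\tau}\tau\le C\delta\rho^{n/2}\Big(\frac t{\rho^2}\Big)^{9/20}.
\]
Thus the errors made at the smaller scales sum geometrically, and we obtain the second bound in \eqref{unif}. Using it with $\rho=\sqrt t$ at all times in $[t/2,t]$, we deduce from \eqref{en2} that $|h|\le C\delta$. If $C\delta<\delta_1$, the interval is therefore all of $[s,T]$.
\end{proof}

By the interior estimates, as $s\to0$ a subsequence converges smoothly on $M\times(0,T]$ to a solution $\bar g+h$ of \eqref{rdt} which satisfies \eqref{unif}. Put
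\begin{equation}\label{omega}
\omega(x,t)=C\,\bar e(x,t)+C\Big(\fint_{Q(x,t)}|h|^2\Big)^{1/2}.
\end{equation}
By \eqref{back} and the linear estimates, $t^{j/2}|\nabla^jh|\le\omega(x,t)$ on $B(x,12\sqrt t)$ for $j\le10$, if $C$ is large. Now define
\begin{equation}\label{flow}
g(t)=\chi_t^*(\bar g+h)(t),\qquad F_t=\chi_t^{-1}\circ\bar F_t .
\end{equation}
This is a Ricci flow. Since $|W|\le C|\nabla h|$, the coordinates $y\circ\chi_t$ show that $(g,F)$ follows $X$ with error $\omega$, after we increase $C$ in \eqref{omega}. By \eqref{unif} and Fubini's theorem, $(g,F)$ is a $C\delta$-physical flow.

\subsection{The Initial Value}\label{init_sec}
\begin{theorem}\label{initial}
If $(g,F)$ is a $\delta$-physical flow with $\delta$ small, then $d_t\to d$ uniformly and $\vol_t\to\m$ weakly.
\end{theorem}
\begin{proof}
By \eqref{morrey}, $\int_X\omega(\cdot,t)^2d\m=O(t^{9/10})$. Since $\vol_t=\int_X\psi_x\vol_t\,d\m(x)$, the convergence of the measures follows from Lemma \ref{average}.

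\emph{Upper bound.} Fix $x_0$ and put $\varrho_t(x)=d_t(F_tx_0,F_tx)$. These functions are uniformly Lipschitz on $X$. On $B(x,\sqrt t)$ we have $|\nabla\varrho_t|\le1+C\omega(x,t)+C|G_u-I|$ a.e. Hence $(|\nabla\varrho_t|-1)_+\to0$ in $L^2(X)$. By lower semicontinuity and (A), every subsequential limit is $1$-Lipschitz. Thus $\limsup_{t\to0}d_t(x_0,x)\le d(x_0,x)$.

\emph{Lower bound.} We must rule out shortcuts through the small set on which $\omega$ does not decay, and for this we use the equation. Let $f$ be the heat flow on $X$ of $d(x_0,\cdot)$ at a small time $\tau$. Then $|\nabla f|\le\ell:=e^{-K\tau}$ by \cite{AGS}, and $\Hess f\in L^2$ by (B). At time $s=r^2$ define $f_s(p)=\int\psi_z(p)f(z)\,d\m(z)$. Clearly $f_s\to f$ uniformly, and $|\nabla f_s|\le C$.

Fix $x$, write $\omega=\omega(x,s)$, and put $b=\fint_{B(x,9r)}\langle\nabla f,\nabla u\rangle\in\R^n$. Then $|b|\le\ell+C\omega$. Outside a set of measure $Cr^n\omega^2$ we have $|G_u-I|\le\frac12$. There the $\nabla u^i$ form a basis, and $|\nabla(f-b\cdot u)|\le C|\langle\nabla f,\nabla u\rangle-G_ub|$. So the Poincar\'e inequality, (B) and \eqref{hess} give
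\[
\lambda(x)^2:=\fint_{B(x,9r)}|\nabla(f-b\cdot u)|^2\le C(\omega+s)+Cs\fint_{B(x,9r)}|\Hess f|^2 .
\]
By the Poincar\'e inequality again, $f-b\cdot u$ is within $C\lambda(x)r$ of a constant in the mean. Lemma \ref{average} now gives $|\nabla f_s|\le\ell+C(\lambda(x)+\omega)$ on $B(x,r)$. Integrating these bounds in $x$, we get
\begin{equation}\label{almostlip}
\int_M\big(|\nabla f_s|^2-\ell^2\big)_+\,d\vol_s=O(s^{1/5}).
\end{equation}

Let $f_{s,t}$ solve the heat equation along the Ricci flow, starting from $f_s$ at time $s$. Bochner's formula gives
\[
(\partial_t-\Delta)|\nabla f_{s,t}|^2=-2|\nabla^2f_{s,t}|^2,\qquad(\partial_t-\Delta)|\nabla^2f_{s,t}|^2\le C\delta t^{-1}|\nabla^2f_{s,t}|^2 .
\]
So $(t-s)|\nabla^2f_{s,t}|^2+|\nabla f_{s,t}|^2\le C$ by the maximum principle, and hence $|f_{s,t}-f_s|\le C\sqrt t$. Also $(|\nabla f_{s,t}|^2-\ell^2)_+$ is a subsolution, so its integral grows at most by the factor $(t/s)^{C\delta}$. Fix $t$ and let $s\to0$ along a subsequence. By \eqref{almostlip}, the limit is $\ell$-Lipschitz for $g(t)$, and it is within $C\sqrt t$ of $f$. Letting $\tau\to0$, we conclude that
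\begin{equation}
d\le d_t+C\sqrt t .
\end{equation}
Hence $d_t\to d$ pointwise. The convergence is uniform, since $d_t\le2d+\sqrt t$ by Lemma \ref{ident} and $X$ is compact.
\end{proof}

\section{Uniqueness}\label{uniq}
Let $(g_1,F^1)$ and $(g_2,F^2)$ be $\delta_0$-physical flows on manifolds $M_1$ and $M_2$, both identified with $X$, and let $\omega$ be the sum of their errors. We first compare the two flows at a single time, and then let the comparison evolve.

\subsection{A Comparison Map}
\begin{lemma}\label{compare}
For every $s$ there is a diffeomorphism $\Phi_s:M_1\to M_2$ such that, for all $x$,
\[
|\Phi_s^*g_2(s)-g_1(s)|\le C\omega(x,s)\ \text{ on }B(x,\sqrt s),\qquad d_{g_2(s)}(\Phi_s(x),x)\le C\delta_0\sqrt s .
\]
\end{lemma}
\begin{proof}
Let $r=\sqrt s$, and let $\psi_z$ be the partition of unity of $g_1(s)$. Define $\Phi_s(p)$ to be the Riemannian center of mass, for $g_2(s)$, of the points $F_s^2(z)$ with weights $\psi_z(p)\,d\m(z)$. These points lie well inside an almost Euclidean chart, so the center $q$ is unique. It solves
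\[
\int\psi_z(p)\exp_q^{-1}(F^2_sz)\,d\m(z)=0.
\]
Let $u_i,y_i$ be the maps of the two flows at $(x,s)$. By Lemma \ref{rigid}, $u_2=Au_1+O(r\omega)$ with $A\in O(n)$. By Lemma \ref{average}, for $|y_1(p)|\le2r$ the equation is an $O(\omega)$ perturbation of $Ay_1(p)-y_2(q)=0$, in the scale invariant $C^1$ norm. So $y_2\circ\Phi_s\circ y_1^{-1}=A+O(\omega)$ in that norm. This gives both estimates, and shows that $\Phi_s$ is a local diffeomorphism, hence onto. By the second estimate, two points with the same image lie in a common set $\{|y_1|\le2r\}$, where $\Phi_s$ is injective.
\end{proof}

\subsection{The Separation Estimate}
\begin{proof}[Proof of Theorem \ref{separation}]
Solve \eqref{rdt} with background $g_1$, starting from $\Phi_s^*g_2(s)$ at time $s$. Here $S=0$. Consider the maximal interval on which $|h|\le\delta_1$. For $t\le2s$, \eqref{sub} and the maximum principle give $|h|\le C\delta_0$. For $t\ge2s$, we combine Lemmas \ref{energy} and \ref{compare} with \eqref{weight}, taking $\rho=\sqrt t$. In both cases
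\[
|h(t)|\le C\delta_0\,(t/s)^{1/10}(s/t)^{9/20}\le C\delta_0\,(s/t)^{1/3}.
\]
So the solution exists up to time $T'$ if $\delta_0$ is small. Normalize $\chi_s=\mathrm{id}$ and put $\Phi_{s,t}=\Phi_s\circ\chi_t^{-1}$. By Hamilton's uniqueness theorem $g_1+h=\Phi_{s,t}^*g_2$, which proves the first estimate. The interior estimates give
\[
|\partial_\tau\Phi_{s,\tau}|_{g_2(\tau)}\le C|\nabla h|\le C(s/\tau)^{1/3}(\tau-s)^{-1/2}.
\]
Integrating from $s$ to $t$, and using \eqref{distort} and Lemma \ref{compare}, gives the second estimate.
\end{proof}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorems \ref{main} and \ref{first}]
Apply the construction of Section \ref{iter_sec} with a sufficiently small multiple of $\delta$. The flow \eqref{flow} is then $\delta$-physical. It has the stated properties by Lemma \ref{ident}, Theorem \ref{initial} and Theorem \ref{scalar}.

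Given two $\delta_0$-physical flows, let $s\to0$ in Theorem \ref{separation}. The identity of $X$ is a uniform limit of maps whose bi-Lipschitz constants, from $g_1(t)$ to $g_2(t)$, tend to $1$. So it is an isometry, and it is smooth by the Myers--Steenrod theorem. This holds for small $t$, and then for all common times by Hamilton's theorem. Finally, if $\gamma$ is an isometry of $X$, then $(g,F\circ\gamma)$ is physical as well, so $\gamma$ preserves $g(t)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{psc}]
We have $\Scal\ge nK\ge0$ and $(\partial_t-\Delta)\Scal=2|\Ric|^2$. By the strong maximum principle, either $\Scal>0$ at the final time or $\Ric\equiv0$. In the second case $K=0$ and the flow is static, so $d=d_{g(t)}$. The spin condition and $\hat A$ do not depend on the smooth structure, by theorems of Wu and Novikov. So the last assertion follows from Lichnerowicz's theorem.
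\end{proof}

\section{Proof of Theorem \ref{scalar}}\label{scal_sec}
Throughout, $(g,F)$ is the flow \eqref{flow} and $\omega$ is given by \eqref{omega}. Thus $\eps t\le\omega\le C\delta$. Section \ref{improve_sec} bounds the excess of $X$ by its Bochner measure, and Section \ref{expand_sec} relates that measure to the scalar curvature of $g(t)$. Section \ref{conj_sec} prepares the test functions, and Section \ref{sum_sec} sums over the scales.

\subsection{Improvement of Flatness}\label{improve_sec}
\begin{lemma}\label{improve}
There is $C_1(n)$ such that for every $\theta\in(0,1/4)$ the following holds, if $\eps$ and $\omega_0$ are small depending on $\theta$. If $u$ is harmonic on $B(x,r)$ and $[u]_{x,r}+\eps r^2\le\omega_0$, then
\begin{equation}
e(x,\theta r)^2\le C_1\theta^4\big(\omega_0^2+r^{2-n}\mu_u(B(x,r/2))\big).
\end{equation}
\end{lemma}
\begin{proof}
Take counterexamples with $\eps_k\to0$ and $\omega_0=\omega_k\to0$. Rescale so that $r=1$. The new curvature bounds satisfy $|K_k|\le\omega_k$, and we may assume that $u_k\to\mathrm{id}$. Since $e(x_k,\theta)\le\theta^{-n/2}\omega_k$, the failure of the inequality gives
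\[
\mu_{u_k}(B(x_k,1/2))\le C(\theta)\,\omega_k^2 .
\]
By (B), the matrices $H_k=(G_{u_k}-I)/\omega_k$ are bounded in $W^{1,2}(B(x_k,1/2))$. By (D) they subconverge strongly in $L^2_{loc}$ to some $H$ with $\|H\|_{L^2}\le1$. Test the inequality $|\frac12\Delta G^{ij}-K_kG^{ij}\m|\le\mu_{u_k}$ with functions $\varphi(u_k)$, where $\varphi$ is smooth with compact support, and divide by $\omega_k$. This shows that $\Delta H=2\kappa I$ for a constant $|\kappa|\le1$. Hence $|D^2H|\le C$ on $B^n(0,1/4)$.

For $\varphi$ supported in $B^n(0,1/4)$, harmonicity and \eqref{area} give
\[
\int\partial_i\varphi(u_k)\,G^{ij}_{u_k}\,d\m=0,\qquad\int\partial_j\varphi(u_k)\sqrt{\det G_{u_k}}\,d\m=0.
\]
Subtract these, divide by $\omega_k$ and pass to the limit. We get $\partial_iH^{ij}=\frac12\partial_j\tr H$.

Let $Y$ be the quadratic vector field with $Y(0)=0$, $DY(0)=\frac12H(0)$ and
\[
\partial_i\partial_lY^j=\tfrac12\big(\partial_iH^{jl}+\partial_lH^{ij}-\partial_jH^{il}\big)(0).
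\]
Then $DY+DY^{\mathsf T}=H(0)+DH(0)y$, and the identity just proved says that $\Delta Y=0$. By (D), $Y$ is a limit of harmonic maps $Y_k$. Put $\tilde u_k=u_k-\omega_kY_k$. On the ball of radius $\theta$, the matrices $(G_{\tilde u_k}-I)/\omega_k$ converge strongly in $L^2$ to $H-H(0)-DH(0)y$, which is at most $C\theta^2$. So $\limsup e(x_k,\theta)/\omega_k\le C\theta^2$, with $C$ independent of $\theta$. This is a contradiction if $C_1>C^2$.
\end{proof}

\subsection{A Weak Formula for the Scalar Curvature}\label{expand_sec}
For a.e.\ $z\in X$, define a symmetric tensor $P$ at $F_t(z)$ by $P^{ij}=\langle\nabla F_t^i,\nabla F_t^j\rangle-g^{ij}(F_t)$. By the chain rule it does not depend on the coordinates. For a smooth function $\varphi$ on $M$, put
\begin{equation}
\mathcal B_t(\varphi)=\int_X\big(\Delta\varphi\,g_{ij}-\nabla_i\nabla_j\varphi\big)(F_t)\,P^{ij}\,d\m .
\end{equation}
This functional is globally defined and linear in $\varphi$. Cutoff functions therefore leave no first order error when the following local formula is summed.

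\begin{lemma}\label{expand}
Fix $(x,t)$. Let $\varphi$ be supported in $\{|y|\le4r\}$, with $r^j|\partial^j\varphi|\le1$ for $j\le3$, and regard it as a function of $y$. Then
\begin{equation}
\int_M(\Scal-nK)\varphi\,d\vol_t+\mathcal B_t(\varphi)=\int_{B(x,9r)}\varphi(u)\,d\mu_u+O\big(r^{n-2}\omega(x,t)^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Rescale so that $r=1$; then $|K|\le\omega$. We write $\approx$ for equality up to $O(\omega^2)$, and $\Delta_0$ for the Euclidean Laplacian. Put
\[
g^{ij}=\delta^{ij}+\gamma^{ij},\qquad y\circ F_t=u+\xi,\qquad G_u=I+H,\qquad\Lambda_{ij}=\Delta_0\varphi\,\delta_{ij}-\partial_i\partial_j\varphi .
\]
Then $\gamma$ in $C^2$, $\xi$ in $W^{1,\infty}$ and $H$ in $L^2$ are all $O(\omega)$. Also $H$ is bounded and $\partial_j\Lambda_{ij}=0$. Since $\Scal\approx\Delta_0\tr\gamma-\partial_i\partial_j\gamma^{ij}$, integration by parts and \eqref{area2} give
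\[
\int\Scal\,\varphi\,d\vol_t\approx\int\Lambda_{ij}\gamma^{ij}\,dy\approx\int\Lambda_{ij}(u)\gamma^{ij}(u)\,d\m .
\]
On the other hand,
\[
\mathcal B_t(\varphi)\approx\int\Lambda_{ij}(u)\big(H^{ij}+2\langle\nabla\xi^i,\nabla u^j\rangle-\gamma^{ij}(u)\big)\,d\m .
\]
As $u$ is harmonic and $\partial_j\Lambda_{ij}=0$, the middle term equals $-2\int\xi^i\,\partial_l\Lambda_{ij}(u)H^{lj}\,d\m\approx0$. Therefore
\begin{equation}\label{exp1}
\int\Scal\,\varphi\,d\vol_t+\mathcal B_t(\varphi)\approx\int\Delta_0\varphi(u)\tr H\,d\m-\int\partial_i\partial_j\varphi(u)H^{ij}\,d\m .
\end{equation}
The Laplacian of $\varphi(u)$ on $X$ is $\partial_i\partial_j\varphi(u)G_u^{ij}$, and its integral vanishes. Also $\int\Delta_0\varphi(u)\sqrt{\det G_u}\,d\m=0$ by \eqref{area}, and $\sqrt{\det G_u}=1+\frac12\tr H+O(|H|^2)$. Hence
\[
-\int\partial_i\partial_j\varphi(u)H^{ij}\,d\m=\int\Delta_0\varphi(u)\,d\m\approx-\frac12\int\Delta_0\varphi(u)\tr H\,d\m .
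\]
So, up to $O(\omega^2)$, the right side of \eqref{exp1} is
\[
\frac12\int\Delta(\varphi(u))\tr H\,d\m=\int\varphi(u)\,d\mu_u+K\int\varphi(u)\tr G_u\,d\m .
\]
The last term is $\approx nK\int\varphi\,d\vol_t$, by \eqref{area2} and $|K|\le\omega$.
\end{proof}

\subsection{The Conjugate Heat Equation}\label{conj_sec}
Fix $t_0\le T$. Let $v=e^{-f}$ be a smooth positive solution of $-\partial_tv=\Delta v-\Scal\,v$ on $M\times(0,t_0]$ with $\int v\,d\vol_t=1$.

\begin{lemma}\label{slow}
There is $t_1\in(0,t_0)$ such that $t^{j/2}|\nabla^jf|+t|\partial_tf|\le C\delta$ for $t\le t_1$ and $j=1,2,3$.
\end{lemma}
\begin{proof}
We have $-\partial_tf=\Delta f-|\nabla f|^2+\Scal$, and so
\[
(-\partial_t-\Delta)|\nabla f|^2\le-2\langle\nabla f,\nabla|\nabla f|^2\rangle-4\Ric(\nabla f,\nabla f)+2\langle\nabla f,\nabla\Scal\rangle .
\]
Thus $m(t)=\max|\nabla f|$ satisfies $-m'\le C\delta(t^{-1}m+t^{-3/2})$, which gives
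\[
m(t)\le m(t_0)(t_0/t)^{C\delta}+C\delta t^{-1/2}.
\]
Hence $\sqrt t\,|\nabla f|\le C\delta$ for small $t$. Integrating the equation against a bump function, we see that $f$ oscillates by at most $C\delta$ on $B(x,\sqrt t)\times[t,2t]$. The interior estimates give the remaining bounds.
\end{proof}

Put $V(x,t)=v(F_t(x),t)$. Its values on $Q(x,t)$ are comparable to one another, and $t|\partial_t\log V|\le C\delta$. Define
\begin{align*}
a(t)&=\int_M(\Scal-nK)\,v\,d\vol_t, & D(t)&=t\int_M\frac{|\nabla^2v|^2}v\,d\vol_t,\\
E(t)&=\frac1t\int_X\bar e(\cdot,t)^2\,V\,d\m, & \Omega(t)&=\frac1t\int_X\omega(\cdot,t)^2\,V\,d\m .
\end{align*}
Then $a'=2\int|\Ric|^2v\ge0$. Perelman's formula \cite{Per} says that $\mathcal F=a+\int|\nabla f|^2v$ satisfies $\mathcal F'=2\int|\Ric+\nabla^2f|^2v$. An integration by parts gives $\int|\nabla f|^4v\le C\int|\nabla^2f|^2v$. Since $\nabla^2v=(df\otimes df-\nabla^2f)v$, it follows that
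\begin{equation}\label{D}
D\le Ct\,(\mathcal F+a)',\qquad\mathcal F\ge a .
\end{equation}

\begin{lemma}\label{ineqs}
For $t\le t_1$ and $\kappa\in(0,1)$,
\begin{align}
|\mathcal B_t(v)|&\le C\kappa D(t)+C\kappa^{-1}\Omega(t),\label{B}\\
\Omega(t)&\le CE(t)+C\int_0^t\Big(\frac st\Big)^{2/5}E(s)\frac{ds}s.\label{OE}
\end{align}
Moreover $E$, $\Omega$ and $|a|$ are $O(t^{-1/5})$ as $t\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{slow}, the function $q=t|\nabla^2v|/v$ satisfies $q+r|\nabla q|\le C$. So $q(F_t)\le q(u)+C\omega$ on $B(x,r)$, in the coordinates $y$. We use \eqref{area} on the set where $|G_u-I|\le\frac12$, whose complement has measure at most $Cr^n\omega^2$. This gives
\[
\int_{B(x,r)}q(F_t)^2\,d\m\le C\int_{B(x,2r)}q^2\,d\vol_t+Cr^n\omega^2,\qquad\int_{B(x,r)}|P|^2\,d\m\le Cr^n\omega^2,
\]
the second bound being immediate from Definition \ref{def_app}. Now $|\mathcal B_t(v)|\le Ct^{-1}\int q(F_t)|P|V\,d\m$ and $q|P|\le\kappa q^2+\kappa^{-1}|P|^2$. So \eqref{B} follows by Fubini's theorem.

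By Lemma \ref{slow} and the bound $|W|\le C\delta/\sqrt t$, the function $\phi=v\circ\chi_t^{-1}$ is slow for $\bar g$. It is comparable to $V(x,t)$ on $Q(x,t)$. By \eqref{back}, $\|S(s)\|_\phi^2\le CsE(s)$. By \eqref{unif}, $\|h(s)\|_\phi=O(s^{9/20-C\delta})$, so the first term of \eqref{en1} disappears when the initial time tends to $0$. The Cauchy--Schwarz inequality then gives
\[
\frac1t\|h(t)\|_\phi^2\le C\Big(\int_0^t\Big(\frac st\Big)^{2/5}\sqrt{E(s)}\,\frac{ds}s\Big)^2\le C\int_0^t\Big(\frac st\Big)^{2/5}E(s)\frac{ds}s .
\]
Together with \eqref{omega} and Fubini's theorem, this proves \eqref{OE}.

Finally $\sup V=O(t^{-C\delta})$, so \eqref{morrey} gives $E\le\Omega=O(t^{-1/10-C\delta})$. The bound on $a$ follows from $0\le ta'\le C\Omega$.
\end{proof}

\subsection{Summation over Scales}\label{sum_sec}
\begin{proof}[Proof of Theorem \ref{scalar}]
Suppose that $\Scal<nK$ somewhere at time $t_0$. Then we can choose $v(t_0)$ so that $a(t_0)<0$. By monotonicity,
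\begin{equation}\label{neg}
a(t)\le a(t_0)<0\qquad\text{for all }t\le t_0 .
\end{equation}
Let $\kappa,\theta>0$ be small dimensional constants, to be chosen. We take $\delta$ and $\eps$ small depending on $\theta$. The constants $C,c$ do not depend on $\kappa$ or $\theta$.

For $t\le t_1$ write $v=\int_X\psi_xv\,d\m(x)$. By Lemmas \ref{average} and \ref{slow}, the nonnegative function $\psi_xv$ has scale invariant $C^3$ norm at most $Cr^{-n}V(x,t)$. It is at least $cr^{-n}V(x,t)$ on $\{|y|\le\frac32r\}$. So Lemma \ref{expand} gives
\[
\int_M(\Scal-nK)\psi_xv\,d\vol_t+\mathcal B_t(\psi_xv)\ge\frac{V(x,t)}t\Big(c\,r^{2-n}\mu_u(B(x,r))-C\omega(x,t)^2\Big).
\]
Lemma \ref{improve}, applied on $B(x,2r)$ with ratio $10^8\sqrt\theta/2$, gives
\[
r^{2-n}\mu_u(B(x,r))\ge c\,\theta^{-2}\,\bar e(x,\theta t)^2-C\omega(x,t)^2 .
\]
Also $V(x,t)\ge\theta^{C\delta}V(x,\theta t)\ge\frac12V(x,\theta t)$. Integrating in $x$, we get
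\[
a(t)+\mathcal B_t(v)\ge c\,\theta^{-1}E(\theta t)-C\Omega(t).
\]
By \eqref{neg} and \eqref{B}, this becomes
\begin{equation}\label{key}
|a(t)|+c\,\theta^{-1}E(\theta t)\le C\kappa D(t)+C\kappa^{-1}\Omega(t).
\end{equation}

For $0<\tau<t_1$, put
\[
\beta(t)=\min(t/\tau,1)^{1/4},\qquad\langle J\rangle=\int_0^{t_1}J(t)\beta(t)\frac{dt}t .
\]
By Lemma \ref{ineqs}, $\langle E\rangle$ and $\langle|a|\rangle$ are finite. Let $C_*$ denote constants which may depend on $X$, $v$ and $\theta$, but not on $\tau$. We estimate the terms of \eqref{key} in turn.
\begin{enumerate}
\item Since $\beta$ is nondecreasing, $\langle E(\theta\,\cdot)\rangle\ge\int_0^{\theta t_1}E\beta\,dt/t\ge\langle E\rangle-C_*$.
\item Since $\beta(t)\le(t/s)^{1/4}\beta(s)$ for $s\le t$, \eqref{OE} gives $\langle\Omega\rangle\le C\langle E\rangle$.
\item Since $0\le t\beta'\le\beta$ and $\int\beta'=1$, \eqref{D} gives
\[
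\langle D\rangle\le C\int_0^{t_1}\beta'(s)\big((\mathcal F+a)(t_1)-(\mathcal F+a)(s)\big)\,ds\le C_*+C\langle|a|\rangle .
\]
\end{enumerate}
Therefore
\[
\langle|a|\rangle+c\,\theta^{-1}\langle E\rangle\le C\kappa\langle|a|\rangle+C\kappa^{-1}\langle E\rangle+C_* .
\]
Choose $\kappa$ with $C\kappa\le\frac12$, and then $\theta$ with $c\,\theta^{-1}\ge C\kappa^{-1}$. We obtain $\langle|a|\rangle\le2C_*$ for every $\tau$. But \eqref{neg} gives $\langle|a|\rangle\ge|a(t_0)|\log(t_1/\tau)$, which is unbounded as $\tau\to0$. This contradiction proves the theorem.
\end{proof}

\end{document}
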